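\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,url}
\usepackage[left=1in,top=1.1in,right=1in,bottom=1.1in,nohead]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CR}{\mathtt{cr}}
\newcommand{\CRC}{\mathtt{cr}^{\circ}}
\newcommand{\CRA}{\mathtt{acr}}
\newcommand{\TW}{\mathtt{tw}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}

\title{Crossing number is hard to approximate within any\\
constant factor, even for cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every constant $c$, it is NP-hard to approximate the crossing number of
3-connected cubic graphs within a factor $c$, even if an additive error $o(N^2)$ is allowed on
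$N$-vertex graphs. For graphs of bounded degree, only approximation schemes had been excluded.
We start from the recently announced hardness of uniform sparsest cut; the Small-Set Expansion
Hypothesis can be used instead. The main tool is a reduction that squares the gap of a balanced
cut problem. It also shows that a ratio of $(\log N)^{1-\eps}$ for cubic graphs would improve,
in slightly superpolynomial time, on the Arora--Rao--Vazirani bound for balanced cuts.
The hardness extends to the rectilinear, convex, 2-page, pair and minor crossing numbers.
In contrast, we give a constant-factor approximation for the anchored problem that Cabello and
Mohar used to prove NP-hardness for near-planar graphs.
\end{abstract}

\section{Introduction}

In a \DEF{drawing} of a graph $G$, the vertices are distinct points of the plane and each edge
is a simple polygonal arc that joins its two ends and avoids all other vertices.
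A \DEF{crossing} consists of two edges and a point interior to both. The smallest number of
crossings in a drawing of $G$ is the \DEF{crossing number} $\CR(G)$. A drawing is \DEF{convex}
if the vertices lie on a circle and the edges are straight chords. Minimizing over convex
drawings gives the \DEF{convex crossing number} $\CRC(G)\ge\CR(G)$. A graph is \DEF{cubic} if
all its degrees are $3$, and \DEF{near-planar} if deleting a suitable edge makes it planar.

Cabello and Mohar~\cite{CM13} proved that computing the crossing number is NP-hard already for
near-planar graphs. With exact computation out of reach in such a simple case, the basic
question is whether the crossing number can be approximated within a constant factor. This has
been studied mostly for graphs of bounded degree, where it has remained open~\cite{Cab,CMT,CT}.

We show that the answer is negative unless P${}={}$NP. For every $c>1$ there is a $\delta>0$
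such that, given a 3-connected cubic graph with $N$ vertices and an integer $k\ge\delta N^2$,
it is NP-hard to tell whether the graph has a convex drawing with at most $k$ crossings or needs
more than $ck$ crossings in every drawing (Theorem~\ref{thm:main}). Since any convex drawing of
a cubic graph has $O(N^2)$ crossings, the gap has the largest possible order of magnitude.

The proof is a reduction from balanced cuts that turns a gap $h$ into a gap $\Omega(h^2)$
(Theorem~\ref{thm:reduction}). We apply it to the hard instances of uniform sparsest cut due to
OpenAI~\cite{OAI}, in the form given by Bonnet~\cite{Bon}. Both are recent preprints, and the
one statement we take from them is Theorem~\ref{thm:source}. The reduction does not depend on
that statement, and it also excludes all constant factors under the Small-Set Expansion
Hypothesis. Because the gap is squared, we further obtain evidence that ratios much below
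$\log N$ will be difficult to achieve (Corollary~\ref{co:log}).

Finally, we explain why the method of~\cite{CM13} cannot produce such gaps: the anchored problem
on which it rests has a constant-factor approximation, whatever the degrees
(Theorem~\ref{thm:anchored}).

\paragraph*{Related work.}
Garey and Johnson~\cite{GJ} proved NP-hardness of the crossing number by a reduction from
{\sc Linear Arrangement}. Hlin\v{e}n\'y~\cite{Hli} extended it to cubic graphs, and other proofs
appear in~\cite{CM13,PSS}. Cabello~\cite{Cab} showed that for some constant $c_0>1$ a
$c_0$-approximation is NP-hard, also for cubic graphs. His reduction is from {\sc Multiway Cut},
which can be approximated within a constant. To our knowledge, no stronger lower bound for
bounded degree was known under any complexity assumption.

The situation is different for unbounded degree. Cabello~\cite{Cab} observed that the reduction
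of Garey and Johnson preserves approximation ratios, so Bonnet's new hardness result for
{\sc Linear Arrangement}~\cite{Bon} already excludes constant factors for general graphs. That
reduction needs vertices of very large degree. As Cabello also points out, its cubic
versions~\cite{Hli,PSS} preserve no gap, because the cost of the arrangement is only a
lower-order term in the crossing number.

On the algorithmic side, a graph of bounded degree with $N$ vertices can be drawn in polynomial
time with $O(\log^2N)\cdot(\CR(G)+N)$ crossings~\cite{LR,EGS,ARV}. Our result shows that the
first factor cannot be made constant, even if the additive term $N$ is relaxed to $o(N^2)$.
Chuzhoy and Tan~\cite{CT} obtained the ratio $2^{O((\log N)^{7/8}\log\log N)}$ for bounded
degree. For near-planar graphs there is an approximation whose ratio is half the maximum
degree~\cite{CM11}.

The closest work in technique is Bonnet's proof~\cite{Bon} that treewidth and cutwidth have no
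constant-factor approximation. We follow it in taking a Cartesian power of the cut instance,
replacing vertices by expanders, and bounding the treewidth of negative instances. The behavior
of sparsest cuts under products is known from~\cite{Bonsma}, and the use of separators to bound
crossing numbers from below goes back to Leighton~\cite{Lei}. Small cutwidth does not suffice
for the positive instances: it bounds the number of crossings by the cutwidth times the number
of edges, whereas we need the square of the cutwidth. We obtain this by a direct count, in the
spirit of the recursive layouts of Bhatt and Leighton~\cite{BL} and of the $O(4^d)$ bound for
the $d$-cube~\cite{Mad}. We also add an expander as a further factor of the product. This makes
the exponent of the power depend only on the gap, so that the reduction applies to arbitrary
graphs.

\paragraph*{Weighted graphs and cuts.}
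A \DEF{weighted graph} assigns a rational weight $w(uv)\ge 0$ to each pair of distinct vertices.
A multigraph is regarded as a weighted graph whose weights are the edge multiplicities. For a
vertex set $S$, the \DEF{cut} $\partial S$ consists of the edges with exactly one end in $S$.
A nonempty vertex set $U$ is \DEF{$h$-linked} if every vertex set $S$ satisfies
\[
  w(\partial S)\ \ge\ h\,p(1-p),\qquad\text{where } p=|S\cap U|/|U|.
\]
We write $\TW(G)$ for the treewidth of $G$. An $\alpha$-approximation is only required to return
a number between the optimum and $\alpha$ times the optimum, so our lower bounds also cover
algorithms that return a drawing.

\paragraph*{Anchored graphs.}
Following~\cite{CM13}, an \DEF{anchored graph} is a graph with a cyclically ordered set of
vertices, its \DEF{anchors}. An \DEF{anchored drawing} lies in a closed disk $\Omega$ and has
the anchors on the boundary in the given order. The least number of crossings in such a drawing
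is denoted by $\CRA(G)$, and $G$ is \DEF{anchored planar} if $\CRA(G)=0$. A subgraph inherits
its anchors and their order. These notions are needed only in Section~\ref{sec:anchored}.

\section{Crossing number}

Section~\ref{sec:reduction} contains the reduction from cuts to crossings.
Section~\ref{sec:cubic} derives the hardness of approximation for cubic graphs.
Section~\ref{sec:extensions} treats other crossing numbers and non-constant ratios.

\subsection{From balanced cuts to crossing number}
\label{sec:reduction}

\begin{theorem}
\label{thm:reduction}
There are absolute constants $c_1,c_2>0$ and an algorithm with the following properties.
Its input consists of positive integers $W,h,d$ and a weighted graph $J$ with $\nu\ge2$ vertices
and total weight at most $W$. In time polynomial in $W$, $h$, $\nu^d$ and the length of the
input, it computes an integer $s\ge dW+h$ and a simple 3-connected cubic graph $H$ with at most
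$c_1(dW+h)s$ vertices such that:
\begin{itemize}
\item[\textup{(a)}] If $0<\eta\le1/2$ and $J$ has a cut of weight at most $1$ with at least
  $\eta\nu$ vertices on each side, then
  \[
    \CRC(H)\ \le\ c_1\bigl(\eta^{-2}+h^2(1-\eta)^d\bigr)s^2 .
  \]
\item[\textup{(b)}] If $J$ has an $h$-linked set with $\sigma\nu$ vertices, then
  \[
    \TW(H)+1\ \ge\ c_2\,\sigma^dhs \qquad\text{and}\qquad \CR(H)\ \ge\ c_2\,(\sigma^dhs)^2 .
  \]
\end{itemize}
\end{theorem}

The case to keep in mind has $\eta$ constant, $\sigma=1$ and $d$ a large multiple of $\log h$.
The bounds on the crossing number are then $O(s^2)$ and $\Omega(h^2s^2)$.

\paragraph{Overview.}
If all balanced cuts of a graph are large, then its crossing number is roughly at least the
square of their size. The converse fails, since one small cut says nothing about the crossings
inside its two sides. We therefore pass to the product of $d$ copies of $J$ and one expander,
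scaled so that weight $1$ in $J$ corresponds to $s$ edges.

If $J$ has a light balanced cut, we apply it in each of the $d$ coordinates in turn and place
the resulting pieces on nested arcs of a circle. The $j$th round cuts $O(s)$ edges. Each of them
spans an arc that is exponentially short in $j$, so all rounds together cause $O(s^2)$
crossings. After $d$ rounds the pieces are small enough that we can afford to cut all edges of
the expander. This leaves tiny pieces, whose internal edges can be drawn arbitrarily.

If instead $J$ is highly linked, then so is the product, because the expander is made as
difficult to cut as $J$. Every balanced cut then has $\Omega(hs)$ edges.

\paragraph{Formal proof.}
We need expanders of every order. There is a constant $\Delta$ such that, for each $t\ge3$, one
can construct in time polynomial in $t$ a loopless multigraph $X_t$ with $t$ vertices, maximum
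degree at most $\Delta$, a Hamiltonian cycle, and
\begin{equation}\label{eq:expander}
  |\partial S|\ \ge\ 3\min\{|S|,\,t-|S|\}\qquad\text{for all } S\subseteq V(X_t).
\end{equation}
To get it, take an explicit family with constant degree and constant edge expansion
(see~\cite[Lemma~2.1]{Din}), delete the loops, repeat each edge a constant number of times, and
add a cycle through all vertices.

Let $V=V(J)$. Let $A$ be a large absolute integer constant, to be fixed at the end of the proof,
and put
\[
  \Lambda=d(W+2)+\Delta h,\qquad z=A\,\nu^d\Lambda^2,\qquad s=\nu^{d+1}z .
\]
The graph $H$ is built in five steps.
\begin{itemize}
\item[(i)] Let $J'$ be the multigraph on $V$ with $\lfloor\nu^2w(uv)\rfloor+3$ edges between any
  two distinct vertices $u,v$. A set of pairs of total weight $\omega$ in $J$ thus carries
  between $\omega\nu^2$ and $(\omega+2)\nu^2$ edges of $J'$.
\item[(ii)] Let $X'$ be obtained from $X_z$ by repeating each edge $h\nu$ times.
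\item[(iii)] Let $M$ be the Cartesian product of $d$ copies of $J'$ and one copy of $X'$.
  Explicitly, its vertex set is $V^d\times V(X')$. A \DEF{line in direction $i$} is a set of
  vertices obtained by fixing all coordinates except the $i$th. We put a copy of $J'$ on each
  line in a direction $i\le d$, and a copy of $X'$ on each line in direction $d+1$.
\item[(iv)] Replace each vertex $v$ of $M$ by a copy of $X_{\deg(v)}$, called the \DEF{gadget}
  of $v$. Attach the edges incident to $v$ to distinct vertices of its gadget. Call the resulting
  multigraph $M'$.
\item[(v)] Replace each vertex $u$ of $M'$ by a cycle of length $\deg(u)$, and attach the edges
  incident to $u$ to distinct vertices of this cycle. The result is $H$.
\end{itemize}

There are $s/\nu^2$ lines in each direction $i\le d$, and $\nu^d$ lines in direction $d+1$.
A \DEF{layer} of $M$ is a set of vertices with the same last coordinate. The degrees in a layer
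add up to at most
\[
  2d\,\nu^{d-1}(W+2)\nu^2+\nu^d\cdot\Delta h\nu\ \le\ 2\Lambda s/z .
\]
The degrees in $M'$ lie between $4$ and $\Delta+1$. Hence at most $2(\Delta+1)\Lambda s/z$
vertices of $H$ originate in any one layer, and
\begin{equation}\label{eq:size}
  |V(H)|\ \le\ 2(\Delta+1)\Lambda s .
\end{equation}

\begin{lemma}
\label{le:connected}
The graph $H$ is simple, cubic and 3-connected.
\end{lemma}
\begin{proof}
The graph consists of disjoint cycles of length at least $4$ and a perfect matching whose edges
join different cycles. So it is simple and cubic, and it suffices to prove that it is
3-edge-connected.

A nontrivial cut of $M$ splits some line, and therefore has at least three edges. A nontrivial
cut of $M'$ either splits a gadget or is a cut of $M$, so it also has at least three edges.
Moreover, $M'$ has no cutvertex: deleting a vertex leaves its gadget connected and destroys only
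one edge of $M$.

Suppose that $H$ has a nontrivial cut with at most two edges. It is not a cut of $M'$, so it
splits one of the cycles from step (v) and consists of two edges of that cycle. Each of the two
arcs of the cycle has a neighbor outside the cycle, which lies on the same side of the cut as
the arc. The cycle then corresponds to a cutvertex of $M'$, a contradiction.
\end{proof}

We first draw $H$ when $J$ has a light balanced cut.

\begin{lemma}
\label{le:drawing}
Let $0<\eta\le 1/2$ and $q=1-\eta$. If some $S\subseteq V$ satisfies $w(\partial S)\le1$ and
$\eta\nu\le|S|\le q\nu$, then $\CRC(H)=O\bigl((\eta^{-2}+h^2q^d)s^2\bigr)$.
\end{lemma}
\begin{proof}
Give the vertex $(x_1,\dots,x_d,t)$ of $M$ the \DEF{label} $(b_1,\dots,b_d,t)$, where $b_i=1$ if
$x_i\in S$ and $b_i=0$ otherwise. Each vertex of $H$ inherits the label of the vertex of $M$ from
which it originates. Place the vertices of $H$ on a circle in lexicographic order of their
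labels, breaking ties arbitrarily, and draw the edges as chords.

For $0\le j\le d+1$, a \DEF{$j$-block} is the set of all vertices whose labels begin with $j$
prescribed entries. Every block is consecutive on the circle. The labels of two adjacent
vertices differ in at most one entry. We say that an edge has \DEF{level} $j$ if they differ in
entry $j$, and level $d+2$ if they are equal.

We charge each crossing to the edge of higher level, breaking ties arbitrarily. An edge $e$ of
level $j$ has both ends in one $(j-1)$-block $Q$, and any chord that crosses $e$ has an end
in $Q$. Thus the charge of $e$ is at most the number of edges of level at most $j$ that have an
end in $Q$.

For $i\le d$, the edges of level $i$ are the copies of the edges of $\partial_{J'}S$ on the lines
in direction $i$. Each such line has at most $3\nu^2$ of them, so there are at most $3s$ in
total. Now let $Q$ be a $(j-1)$-block with $1\le j\le d+1$. Membership in $Q$ confines at least
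$j-2$ of the first $d$ coordinates, not counting the $i$th, to sets of size at most $q\nu$.
Hence $Q$ meets at most $q^{j-2}s/\nu^2$ lines in direction $i$. Since $q\ge1/2$, the number of
edges of level $i$ with an end in $Q$ is at most
\begin{equation}\label{eq:block}
  3q^{j-2}s\ \le\ 6q^{j-1}s .
\end{equation}
We distinguish three kinds of edges.
\begin{itemize}
\item \emph{Levels $1,\dots,d$.} By (\ref{eq:block}), an edge of level $j$ has charge at most
  $6jq^{j-1}s$. The total charge of these levels is at most
  \[
    \sum_{j=1}^d 3s\cdot 6jq^{j-1}s\ \le\ 18\,\eta^{-2}s^2 .
  \]
\item \emph{Level $d+1$.} These are the edges of the copies of $X'$. Each vertex of $M$ is
  incident to at most $\Delta h\nu$ of them, so there are at most $\Delta hs$ in total.
  A $d$-block originates from at most $q^d\nu^dz$ vertices of $M$, so at most $\Delta hq^ds$ of
  these edges have an end in it. Using (\ref{eq:block}) for the lower levels, the total charge
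  is at most
  \[
    \Delta hs\,\bigl(6dq^ds+\Delta hq^ds\bigr)
    \ \le\ \bigl(3\Delta d^2q^d+(3\Delta+\Delta^2)h^2q^d\bigr)s^2 .
  \]
  Here $d^2q^d\le d^2e^{-\eta d}\le\eta^{-2}$.
\item \emph{Level $d+2$.} By (\ref{eq:size}) there are at most $3(\Delta+1)\Lambda s$ such edges.
  A $(d+1)$-block originates in a single layer, so at most $6(\Delta+1)\Lambda s/z$ edges of $H$
  have an end in it. As $z\ge\Lambda^2$, the total charge is at most $18(\Delta+1)^2s^2$.
\end{itemize}
The three bounds add up to the claimed one.
\end{proof}

We turn to the lower bound. For the next two lemmas, let $U$ be an $h$-linked set of $J$ with
$|U|=\sigma\nu$, and put
\[
  U^*=U^d\times V(X'),\qquad \lambda=\sigma^dhs .
\]
The arguments adapt those of~\cite{Bon} to a subset $U$ and to gadgets of unequal sizes.

\begin{lemma}
\label{le:product}
The set $U^*$ is $\lambda$-linked in $M$.
\end{lemma}
\begin{proof}
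Let $S\subseteq V(M)$ and $p=|S\cap U^*|/|U^*|$. For a line $L$ that meets $U^*$, let $p_L$ be
the fraction of $L\cap U^*$ that lies in $S$. Let $\theta_i$ be the average of $p_L(1-p_L)$ over
the lines in direction $i$ that meet $U^*$.

Choose $a,b\in U^*$ independently and uniformly, and change $a$ into $b$ one coordinate at a
time. The vertices before and after step $i$ are two independent uniform elements of
$L\cap U^*$, where $L$ is a uniformly random line in direction $i$ meeting $U^*$. They are
separated by $S$ with probability $2\theta_i$. If $S$ separates $a$ from $b$, then it separates
the two vertices of some step. Therefore
\begin{equation}\label{eq:tensor}
  p(1-p)\ \le\ \theta_1+\dots+\theta_{d+1}.
\end{equation}

In each direction $i\le d$ there are $\sigma^{d-1}s/\nu^2$ lines meeting $U^*$. Since $U$ is
$h$-linked, each such line $L$ contains at least $h\nu^2p_L(1-p_L)$ edges of $\partial S$.
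In direction $d+1$ there are $\sigma^d\nu^d$ lines meeting $U^*$. By (\ref{eq:expander}), each
contains at least $h\nu z\,p_L(1-p_L)$ edges of $\partial S$. In both cases, direction $i$
contributes at least $\lambda\theta_i$ edges. Now (\ref{eq:tensor}) gives
$|\partial S|\ge\lambda p(1-p)$.
\end{proof}

\begin{lemma}
\label{le:treewidth}
We have $\TW(H)+1\ge \dfrac{2\lambda}{9(\Delta+1)}$.
\end{lemma}
\begin{proof}
Define a probability measure $\mu$ on $V(M')$ by choosing a uniform vertex of $U^*$ and then a
uniform vertex of its gadget. Each gadget has at least $h\nu$ vertices, and
$|U^*|\,h\nu=\lambda$. So every vertex has measure at most $1/\lambda\le1/2$. We claim that
\begin{equation}\label{eq:measure}
  |\partial_{M'}S'|\ \ge\ \lambda\,\mu(S')\bigl(1-\mu(S')\bigr)
  \qquad\text{for all } S'\subseteq V(M').
\end{equation}
Let $S$ be the set of vertices of $M$ that have more than half of their gadget in $S'$, and let
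$p=|S\cap U^*|/|U^*|$. Let $r$ be the number of vertices in the symmetric difference of $S'$ and
the union of the gadgets of $S$. By (\ref{eq:expander}), at least $3r$ edges of
$\partial_{M'}S'$ lie inside gadgets. Each vertex of $M'$ is incident to only one edge that
leaves its gadget, so at least $|\partial_MS|-r$ edges of $\partial_{M'}S'$ lie between gadgets.
Lemma~\ref{le:product} gives
\[
  |\partial_{M'}S'|\ \ge\ \lambda p(1-p)+2r .
\]
Since $|\mu(S')-p|\le r/\lambda$ and $x(1-x)$ is $1$-Lipschitz on $[0,1]$, the claim follows.

An optimal tree decomposition of $M'$ has a bag $T$ such that each component of $M'-T$ has
measure at most $1/2$. These components and the single vertices of $T$ partition $V(M')$ into
parts of measure at most $1/2$. Some union $S'$ of parts has measure between $1/3$ and $2/3$:
take a part of measure at least $1/3$ if there is one, and otherwise add parts until the measure
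reaches $1/3$. Every edge of $\partial_{M'}S'$ has an end in $T$, so (\ref{eq:measure}) yields
$(\Delta+1)|T|\ge2\lambda/9$. Finally, $|T|\le\TW(M')+1\le\TW(H)+1$, because $M'$ is a minor
of $H$.
\end{proof}

The last ingredient is a well-known form of Leighton's bound.

\begin{lemma}
\label{le:leighton}
Every graph $G$ satisfies $(\TW(G)+1)^2=O(|V(G)|+\CR(G))$.
\end{lemma}
\begin{proof}
Take an optimal drawing in which no three edges share an interior point, and turn each crossing
into a vertex. This gives a planar graph $P$ with $|V(G)|+\CR(G)$ vertices. By the planar
separator theorem~\cite{LT}, it has a tree decomposition with bags of size $O(\sqrt{|V(P)|})$.
In each bag, replace every crossing by the at most four ends of its two edges. Every edge of $G$
now has both ends in some bag. A vertex $v$ of $G$ and the crossings on its edges induce a
connected subgraph of $P$, so the bags containing $v$ form a subtree. We have obtained a tree
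decomposition of $G$ whose bags are at most four times larger.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The running time and the inequality $s\ge dW+h$ are clear from the construction. The bound on
$|V(H)|$ is (\ref{eq:size}), since $\Lambda=O(dW+h)$. Lemma~\ref{le:connected} gives the
structure of $H$, Lemma~\ref{le:drawing} gives (a), and Lemma~\ref{le:treewidth} gives the first
inequality of (b).

By Lemmas~\ref{le:treewidth} and~\ref{le:leighton}, we have $|V(H)|+\CR(H)\ge c_3\lambda^2$ for
an absolute constant $c_3>0$ that does not depend on $A$. Since $\sigma\ge1/\nu$,
\[
  \lambda^2\ \ge\ \nu^{-2d}s^2\ \ge\ \nu^{-d}zs\ \ge\ A\Lambda s\ \ge\ \frac{A\,|V(H)|}{2(\Delta+1)} .
\]
Taking $A\ge4(\Delta+1)/c_3$, we get $|V(H)|\le c_3\lambda^2/2$, and hence
$\CR(H)\ge c_3\lambda^2/2$.
\end{proof}

\subsection{Crossing number of cubic graphs}
\label{sec:cubic}

We use the following statement. It is Lemma~3 of Bonnet~\cite{Bon}, who derives it from
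OpenAI's reduction to uniform sparsest cut~\cite{OAI}.

\begin{theorem}[\cite{OAI,Bon}]
\label{thm:source}
Let $\eta=1/40000$. For every fixed integer $h\ge1$ there are a constant $W$ and a
polynomial-time algorithm that maps a 3-CNF formula to a weighted graph $J$ with $\nu\ge2$
vertices and total weight at most $W$, such that:
\begin{itemize}
\item if the formula is satisfiable, then $J$ has a cut of weight at most $1$ with at least
  $\eta\nu$ vertices on each side;
\item if the formula is unsatisfiable, then $V(J)$ is $h$-linked.
\end{itemize}
\end{theorem}

Our main result now follows.

\begin{theorem}
\label{thm:main}
For every $c>1$ there is a $\delta>0$ such that the following problem is NP-hard: given a simple
3-connected cubic graph $H$ with $N$ vertices and an integer $k\ge\delta N^2$, distinguish between
\[
  \CRC(H)\le k \qquad\text{and}\qquad \CR(H)>ck .
\]
Consequently, unless $\mathrm{P}=\mathrm{NP}$, there is no constant $c$ for which a
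polynomial-time algorithm computes, for all such graphs, a number between $\CR(H)$ and
$c\cdot\CR(H)+o(N^2)$.
\end{theorem}
\begin{proof}
Let $\eta=1/40000$ and $K=\lceil c_1(\eta^{-2}+1)\rceil$. Choose $h$ with $c_2h^2>cK$, and then
$d$ with $h^2(1-\eta)^d\le1$. Given a formula, construct $J$ by Theorem~\ref{thm:source}.
Apply Theorem~\ref{thm:reduction} to obtain $H$ and $s$, and set $k=Ks^2$. As $h$, $d$ and $W$
depend only on $c$, this takes polynomial time. Moreover, $k\ge\delta N^2$ for
$\delta=(c_1(dW+h))^{-2}$.

If the formula is satisfiable, part (a) gives $\CRC(H)\le k$. Otherwise part (b) applies with
$\sigma=1$ and gives $\CR(H)\ge c_2h^2s^2>ck$.

For the last statement, use the gap $c+1$ in place of $c$. On positive instances with $N$ large,
the algorithm returns at most $ck+o(N^2)\le(c+1)k$. On negative instances it returns more than
$(c+1)k$. Instances of bounded size can be solved by exhaustive search.
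\end{proof}

\subsection{Extensions}
\label{sec:extensions}

Our upper bound comes from a very restricted kind of drawing, while our lower bound uses only
the treewidth. The same instances therefore serve for many variants.

The \DEF{rectilinear crossing number} requires all edges to be straight segments.
The \DEF{2-page crossing number} requires the vertices to lie on a line and each edge to stay on
one side of it. The \DEF{pair crossing number} counts pairs of edges that cross, rather than
crossings. The \DEF{minor crossing number} of $G$ is the least crossing number of a graph that
has $G$ as a minor.

\begin{corollary}
\label{co:variants}
On 3-connected cubic graphs, it is NP-hard to approximate within any constant factor the convex,
rectilinear, 2-page, minor and pair crossing numbers, as well as the crossing number in any
fixed orientable surface.
\end{corollary}
\begin{proof}
The first three parameters lie between $\CR$ and $\CRC$. The minor crossing number equals $\CR$
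on cubic graphs~\cite{Hli}. For these, Theorem~\ref{thm:main} applies directly.

Let $\xi$ be one of the other two parameters, so that $\xi\le\CRC$. In the proof of
Theorem~\ref{thm:main} we have $N\le c_1s^2$, positive instances have $\xi(H)\le Ks^2$, and
negative instances have $\TW(H)+1\ge c_2hs$. As $h$ can be any constant, it is enough to show
that $(\TW(H)+1)^2=O(N+\xi(H))$. For a fixed surface, the proof of Lemma~\ref{le:leighton} works
with the separator theorem of Gilbert, Hutchinson and Tarjan~\cite{GHT}.

For the pair crossing number, take an optimal drawing and let $\Sigma$ be the intersection graph
of its edges, viewed as closed arcs. Then $\Sigma$ has at most $\xi(H)+3N$ edges.
Lee~\cite{Lee} proved that an intersection graph of arcs in the plane with $m$ edges has a
$2/3$-balanced vertex separator of size $O(\sqrt m)$. This applies to every induced subgraph of
$\Sigma$. Dvo\v{r}\'ak and Norin~\cite{DN} proved that a graph has treewidth $O(a)$ if all its
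subgraphs have such separators of size at most $a$. Hence $\TW(\Sigma)=O(\sqrt{N+\xi(H)})$.
Replacing each edge of $H$ by its two ends turns a tree decomposition of $\Sigma$ into one of
$H$, because the edges at any vertex are pairwise adjacent in $\Sigma$.
\end{proof}

Theorem~\ref{thm:reduction} can also be applied to the standard bicriteria version of minimum
bisection.
\begin{quote}
{\sc Bisection}$(\beta,\rho)$.\\
\emph{Input:} A multigraph with an even number $\nu$ of vertices, and an integer $b\ge1$.\\
\emph{Positive instances:} Some cut with $\nu/2$ vertices on each side has at most $b$ edges.\\
\emph{Negative instances:} Every cut with at least $\beta\nu$ vertices on each side has at least
$\rho b$ edges.
\end{quote}

\begin{corollary}
\label{co:bisection}
Let $0<\beta\le1/4$ and $\rho\ge4$, and put $\gamma=4\log_2\frac1{1-\beta}<2$.
In time polynomial in $\nu^{\log\rho}$ and the number of edges,
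\textup{\textsc{Bisection}}$(\beta,\rho)$ reduces to distinguishing $\CR(H)\le k$ from
$\CR(H)\ge\Omega(\rho^{2-\gamma})\,k$ for cubic graphs $H$. The hidden constant is absolute.
\end{corollary}
\begin{proof}
Give each edge weight $1/b$. Apply Theorem~\ref{thm:reduction} with $h=\lfloor\rho/2\rfloor$ and
$d=\lceil2\log_2h\rceil$, and set $k=\lceil5c_1\rceil s^2$. For a positive instance, part (a)
with $\eta=1/2$ gives $\CR(H)\le k$.

Consider a negative instance with vertex set $V$. Start with $U=V$ and repeat the following step
for as long as it is possible and $|V\setminus U|<\beta\nu$: find $S\subseteq U$ with
$|S|\le|U|/2$ such that the edges between $S$ and $U\setminus S$ weigh less than $\rho|S|/\nu$,
and remove $S$ from $U$. Throughout the process we have $w(\partial U)<\rho$ and
$|U|\ge(1-\beta)\nu/2\ge\beta\nu$. Since the instance is negative, $|V\setminus U|$ stays below
$\beta\nu$. So the process ends because no suitable $S$ exists. At that point, every
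$S\subseteq V$ satisfies
\[
  w(\partial S)\ \ge\ \frac{\rho}{\nu}\min\{|S\cap U|,|U\setminus S|\}\ \ge\ h\,p(1-p),
  \qquad\text{where } p=|S\cap U|/|U| .
\]
Thus part (b) applies with $\sigma\ge1-\beta$. Since
$(1-\beta)^{2d}\ge(1-\beta)^{4\log_2h+2}\ge h^{-\gamma}/2$, we get
$\CR(H)\ge c_2h^{2-\gamma}s^2/2$.
\end{proof}

The Small-Set Expansion Hypothesis implies that {\sc Bisection}$(1/4,\rho)$ is NP-hard for every
constant $\rho$~\cite{RST}; see also~\cite[Theorem~4.1]{WAPL}. Under that hypothesis,
Corollary~\ref{co:bisection} excludes every constant factor for cubic graphs without any use of
Theorem~\ref{thm:source}.

The algorithm of Arora, Rao and Vazirani~\cite{ARV} solves {\sc Bisection}$(\beta,\rho)$ in
polynomial time for small constant $\beta$ and some $\rho=O(\sqrt{\log\nu})$. We are not aware of
any improvement of the exponent $1/2$, even in quasipolynomial time. A sufficiently good
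algorithm for the crossing number would give one.

\begin{corollary}
\label{co:log}
Let $0<\eps<1$. Suppose that the crossing number of cubic graphs with $N$ vertices has a
polynomial-time $O((\log N)^{1-\eps})$-approximation. Then there is a constant $\beta>0$ such
that \textup{\textsc{Bisection}}$\bigl(\beta,(\log\nu)^{1/2-\eps/4}\bigr)$ can be solved on
simple graphs in time $\nu^{O(\log\log\nu)}$.
\end{corollary}
\begin{proof}
Choose $\beta$ so that $\gamma\le\eps/2$. Corollary~\ref{co:bisection} produces a graph with
$N=\nu^{O(\log\log\nu)}$ vertices and a gap of
\[
  \Omega\bigl((\log\nu)^{(1/2-\eps/4)(2-\eps/2)}\bigr)\ =\ \Omega\bigl((\log\nu)^{1-3\eps/4}\bigr).
\]
On this graph the approximation ratio is $O((\log\nu\,\log\log\nu)^{1-\eps})$, which is smaller
than the gap once $\nu$ is large.
\end{proof}

\section{Anchored crossing number}
\label{sec:anchored}

The hardness result for near-planar graphs in~\cite{CM13} is derived from the NP-hardness of
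computing $\CRA(G)$ when $G$ is the vertex-disjoint union of two anchored planar graphs, a red
graph $R$ and a blue graph $B$. This problem behaves differently from the crossing number of
cubic graphs.

\begin{theorem}
\label{thm:anchored}
There is a randomized polynomial-time algorithm that, given an anchored graph $G$ decomposed
into two vertex-disjoint anchored planar graphs $R$ and $B$, finds an anchored drawing of $G$
whose expected number of crossings is $O(\CRA(G))$. Every crossing of this drawing is between a
red and a blue edge.
\end{theorem}

We keep $B$ fixed and move each red vertex next to a red anchor. To choose the anchors, we round
the metric relaxation of the $0$-extension problem~\cite{CKR}. The following theorem of Englert
et al.\ allows us to do this without creating red-red crossings.

\begin{theorem}[\cite{Eng}]
\label{thm:englert}
There are a constant $\kappa$ and a randomized polynomial-time algorithm with the following
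properties. Given a connected planar graph with positive edge lengths $\ell$ and a nonempty set
$T$ of vertices, it computes a map $f$ from the vertex set to $T$ that fixes $T$ pointwise.
Each set $f^{-1}(a)$ induces a connected subgraph, and
$\mathbb E[\dist_\ell(f(u),f(v))]\le\kappa\,\ell(uv)$ for every edge $uv$.
\end{theorem}

Crossing-free anchored drawings can be found by planarity testing, so we may assume that
$\CRA(G)\ge1$. We may also assume that every component of $R$ has an anchor, as the other
components can be added at the end inside a face.

Fix a crossing-free anchored drawing of $B$ that meets the boundary of $\Omega$ only at the blue
anchors, and put the red anchors on the boundary in their prescribed places. The \DEF{cost} of a
curve in $\Omega$ that avoids the blue vertices is its number of crossings with blue edges. For
red anchors $a,a'$, let $D(a,a')$ be the least cost of a curve joining them. Consider the linear
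program
\begin{equation}\label{eq:lp}
\begin{aligned}
  \text{minimize}\quad &\textstyle\sum_{e\in E(R)}\ell(e)\\
  \text{subject to}\quad &\ell(P)\ge D(a,a') &&\text{for each path $P$ in $R$ between anchors $a,a'$},\\
  &\ell(e)\ge 1/|E(R)| &&\text{for each } e\in E(R).
\end{aligned}
\end{equation}
It can be solved in polynomial time, because violated constraints are found by computing
shortest paths.

\begin{lemma}
\label{le:lp}
The optimum of \textup{(\ref{eq:lp})} is at most $\CRA(G)+1$.
\end{lemma}
\begin{proof}
Two red anchors $a,a'$ divide the boundary of $\Omega$ into two arcs. By planar duality,
$D(a,a')$ is the least number of edges whose removal from $B$ separates the blue anchors on one
arc from those on the other. By Menger's theorem, $B$ contains $D(a,a')$ edge-disjoint paths
between the two arcs. In every anchored drawing of $G$, a red path from $a$ to $a'$ meets each of
these paths. It does so in a crossing, since $R$ and $B$ share no vertex. Hence we get a feasible
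solution from an optimal drawing by letting $\ell(e)$ be $1/|E(R)|$ plus the number of crossings
of $e$ with blue edges.
\end{proof}

\begin{lemma}
\label{le:round}
Let $f$ map $V(R)$ to the red anchors so that each $f^{-1}(a)$ contains $a$ and induces a
connected subgraph. Then one can find in polynomial time an anchored drawing of $G$ with at most
$\sum_{uv\in E(R)}D(f(u),f(v))$ crossings, all of them red-blue.
\end{lemma}
\begin{proof}
Take a crossing-free anchored drawing of $R$ that meets the boundary of $\Omega$ only at its
anchors. Contract a spanning tree of each $f^{-1}(a)$ onto $a$. The remaining edges become loops
and \DEF{chords}, that is, arcs between different anchors. No two of them cross.

We redraw the chords one at a time in the disk that contains $B$. We maintain two properties.
First, each redrawn chord has minimum cost among all curves with its ends. Second, the redrawn
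chords are the image of the corresponding original chords under a homeomorphism of $\Omega$
that fixes the boundary.

Let $aa'$ be the next chord. The redrawn chords divide $\Omega$ into regions, and the
homeomorphism specifies a region $Q$ in which $aa'$ has to be drawn. Take a cheapest curve from
$a$ to $a'$ in $\Omega$, in general position. Each chord separates $\Omega$, so a maximal piece
of the curve outside $Q$ begins and ends on the same chord bounding $Q$. We replace the piece by
a curve in $Q$ that runs beside this chord. The cost does not increase, because every part of a
cheapest curve is itself cheapest. Thus $Q$ contains a simple curve of cost $D(a,a')$ from $a$
to $a'$. We find one by breadth-first search in the dual of the current arrangement and use it
for $aa'$. Both properties are preserved.

A loop at an anchor $a$ bounds a disk that meets the boundary of $\Omega$ only at $a$. This disk
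contains no chord, only other loops at $a$. We can therefore restore the loops and undo the
contractions in small neighborhoods of the red anchors. These neighborhoods avoid $B$, so no
further crossings arise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anchored}]
Let $\ell$ be an optimal solution of (\ref{eq:lp}). Apply Theorem~\ref{thm:englert} to each
component of $R$, with its anchors as the set $T$, and pass the resulting map $f$ to
Lemma~\ref{le:round}. By feasibility of $\ell$ and Lemma~\ref{le:lp}, the expected number of
crossings is at most
\[
  \sum_{uv\in E(R)}\mathbb E\bigl[\dist_\ell(f(u),f(v))\bigr]
  \ \le\ \kappa\sum_{e\in E(R)}\ell(e)\ \le\ 2\kappa\,\CRA(G).\qedhere
\]
\end{proof}

Thus no reduction to this anchored problem can produce arbitrarily large constant gaps, unless NP
has randomized polynomial-time algorithms. Theorem~\ref{thm:anchored} does not cover all
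near-planar graphs, and we leave open whether their crossing number has an approximation whose
ratio is a constant independent of the degrees.

\end{document}
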